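# The Hitchin connection in arbitrary dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a smooth projective family of any dimension and a connected reductive group $G$, we show that the non abelian theta functions on moduli of semistable $G$-bundles with vanishing Chern classes form a vector bundle with a canonical projectively flat connection. The connection comes from a rigidity property of the quantized Dolbeault moduli space.

## 1. Introduction

This paper is devoted to Theorem 3.1.1, which extends Hitchin's projectively flat connection from families of curves to smooth projective families $X/S$ of any dimension. Let $N/S$ be the normalization of a component of the moduli space of flat unitary $G$-bundles, and let $L$ be a line bundle on $N$ which is nef and big on the fibers. We prove that the spaces $H^0(N_s,L)$ form a vector bundle on $S$ with a canonical projectively flat connection. Every projective family thus has quantum representations of $\pi_1(S)$. Remark 3.1.2 discusses earlier work, and §3.8 compares our connection with Hitchin's. We now outline the argument.

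On curves, the known constructions use explicit information on the singularities, the canonical class, the vector fields and the one-forms of $N$. In higher dimension this information is not available. We work instead on the Dolbeault moduli space. Proposition 2.4.1 realizes $N$ as a Lagrangian fixed component of an integrable system $M\to A$ with symplectic singularities. The rest of the paper applies to any such system.

In §3.2 we use the boundary of de Cataldo's projective compactification [dC] of $M$ to prove that the fibers $N_s$ are of Calabi–Yau type. This yields the vanishing of the higher cohomology of $L$.

In §§3.3–3.4 we extend the sheaf of differential operators on $L$ to a quantization $\mathcal W$ of $M$. The key step is Lemma 3.5.1. It shows that, over a dense open subset of $A$, the first differential of the spectral sequence of $\mathcal W$ is the de Rham differential of $A$, and that Euler's homotopy extends across the discriminant. It follows that $\mathcal W$ is rigid and carries a unique flat connection over $S$ (Proposition 3.6.1). In §3.7 we restrict this connection to $N$ and obtain a heat operator.

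### 1.1. Notation

We work over $\mathbb C$. A subscript $s$ denotes a fiber over $s\in S$. On a $\mathbb G_m$-variety, a function has weight $w$ if $f(t\cdot m)=t^wf(m)$, a subscript $w$ denotes the part of weight $w$, and $e$ is the Euler vector field. Differential forms, Poisson brackets and differential operators are relative to $S$, unless we say otherwise. We will often use that a closed form $\eta$ of weight $w\ne0$ is exact:
$$\eta=w^{-1}\,d(\iota_e\eta).\tag{1}$$

## 2. Dolbeault moduli spaces as integrable systems

### 2.1. The moduli spaces

**Set-up 2.1.1.** Let $S$ be a smooth connected variety. Let $X/S$ be smooth and projective, with connected fibers of dimension $n$ and a relatively ample $\mathcal O_X(1)$. Let $G$ be a connected reductive group. Fix an invariant symmetric form on its Lie algebra which is definite on a compact form.

Let $M_D/S$ be Simpson's relative Dolbeault moduli space [S2], with its reduced structure. Its points are the polystable $G$-Higgs bundles $(E,\theta)$ with vanishing rational Chern classes. The Hitchin morphism is $\mathbb G_m$-equivariant and projective [dC, Proposition 2.2.2]. The Non Abelian Hodge Theorem gives a homeomorphism between $M_{D,s}$ and the Betti moduli space, and it preserves automorphism groups.

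Let $N_D\subseteq M_D$ be the locus $\theta=0$. It is the moduli space of semistable $G$-bundles with vanishing rational Chern classes, or equivalently of flat unitary $G$-bundles. For a reductive subgroup $H\subseteq G$, let $M_D^H\subseteq M_D$ be the closed locus where the automorphism group contains a conjugate of $H$.

### 2.2. Local triviality over the base

For vector bundles, the corresponding statement on Kuranishi spaces is due to Ono [On].

**Lemma 2.2.1. (Local triviality)** *Let $x\in M_{D,s}$. The formal completion of $M_D$ at $x$ is isomorphic over $S$ to the product of the completions of $M_{D,s}$ and of $S$. The isomorphism preserves the loci $M_D^H$ and $N_D$.*

*Proof.* Let $(E,\theta)$ represent $x$, and let $H_x$ be its automorphism group. On $\mathfrak g=A^\bullet(X_s,\operatorname{ad}E)$ we have the operators $D''=\bar\partial+\theta$ and $D'=\partial+\theta^*$ of a harmonic metric. They commute with $H_x$, anticommute with each other, have square zero, and satisfy the $D'D''$-lemma [S1, §2].

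Let $(B,\mathfrak m)$ be an Artinian quotient of $\mathcal O_{S,s}$, and let $\mu$ be a Beltrami differential for $X_B$. The Dolbeault algebra of $X_B$ is $A^\bullet(X_s)\otimes B$, with differential $\bar\partial+[\partial,\iota_\mu]$. Set
$$D''_\mu=D''+[D',\iota_\mu].$$
Since $\iota_\mu\theta^*=0$, the deformations of $(E,\theta)$ over $X_B$ are the gauge classes of those $\alpha\in\mathfrak g^1\otimes\mathfrak m$ for which $D''_\mu+\alpha$ is flat.

The operator $D''_\mu$ anticommutes with $D'$. By the integrability of $\mu$, its curvature is $\pm D'(\iota_\mu\theta)$. The complex $(\operatorname{Im}D',D'')$ is acyclic. By induction on the length of $B$, we thus find an $H_x$-invariant $\alpha_0\in\operatorname{Im}D'\otimes\mathfrak m$ with $D''_\mu+\alpha_0$ flat. With this differential,
$$\mathfrak g\otimes B\longleftarrow\operatorname{Ker}D'\otimes B\longrightarrow(\operatorname{Ker}D'/\operatorname{Im}D')\otimes B$$
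are equivariant morphisms of differential graded Lie algebras. They are quasi-isomorphisms modulo $\mathfrak m$.

The last algebra has zero differential and does not depend on $\mu$. By [GM], the $H_x$-equivariant hull is therefore the product of the completion of $S$ with the quadratic cone of $(E,\theta)$. Luna's slice theorem gives the assertions on $M_D$ and $M_D^H$, as in [S2, Theorem 10.4].

If $\theta=0$, then $\alpha_0=0$ and everything is graded by the holomorphic degree. The isomorphism is then $\mathbb G_m$-equivariant, and $N_D$ is the fixed locus near $x$. ∎

### 2.3. Conical integrable systems

Let $M$ be a normal irreducible $\mathbb G_m$-variety in which $0$-limits exist. Its *sink* $N$ is the closure of the set of limits of general points. By Sumihiro's theorem, $N$ is covered by invariant affine open subsets of $M$, and on these all weights are non negative. Hence:

- $N$ is a connected component of the fixed locus;
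- the set $M^0$ of points with limit in $N$ is open and affine over $N$;
- $\mathcal O_N$ is the weight zero part of $\mathcal O_{M^0}$.

In particular, $N$ is normal. If $M$ is flat over $S$, then so is $N$, and the weight zero part commutes with base change.

**Set-up 2.3.1. (Conical integrable system)** Let $p:M\to S$ be a $\mathbb G_m$-invariant morphism with the following properties.

(a) It is formally locally trivial. Its fibers are irreducible of dimension $2d$, and have symplectic singularities [Be] for a relative form $\sigma$ of weight one.

(b) The algebra $p_*\mathcal O_M$ is finitely generated, Poisson commutative and non negatively graded, with weight zero part $\mathcal O_S$. The morphism $h:M\to A:=\operatorname{Spec}_Sp_*\mathcal O_M$ is projective.

(c) The sink $N$ has relative dimension $d$.

In this set-up, $M$ has rational Gorenstein singularities, $\omega_{M/S}$ is trivial, and $N/S$ is flat and projective. Each $M_s$ is a conical integrable system over a point, with sink $N_s$. Put $\lambda=\iota_e\sigma$, so that $\sigma=d\lambda$.

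By Kaledin [Ka], each $M_s$ has finitely many symplectic leaves. Along a leaf of codimension two, it is formally the product of a smooth variety and an ADE singularity. Let $\Sigma\subset M$ be the closed union of the leaves of codimension at least four.

**Lemma 2.3.2.** *In Set-up 2.3.1:*

1. *The projective subvarieties of $M_s$ which meet the smooth locus have dimension at most $d$.*
2. *The general fiber $P$ of $h$ is a Lagrangian abelian variety contained in the smooth locus.*
3. *The general point of $N_s$ is a smooth point of $M_s$. The subsets $\Sigma\cap N\subset N$ and $h(\Sigma)\subset A$ have codimension at least two.*

*Proof.* The form $\lambda$ extends to an equivariant resolution of $M_s$. Holomorphic one-forms on projective manifolds are closed, so the subvarieties in (1) are isotropic. This proves (1).

Consider a leaf of dimension $2k$. Its image under $h$ has dimension at most $k$, by Poisson commutativity. Its fixed locus has dimension at most $k$, since it is isotropic. Together with (1), this gives $\dim A=d+\dim S$ and proves (3). It also shows that $P$ is Lagrangian and misses the singular locus. The tangent bundle of $P$ is isomorphic to its conormal bundle, which is trivial. ∎

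### 2.4. The case of Dolbeault moduli spaces

**Proposition 2.4.1. (Dolbeault moduli spaces are conical integrable systems)** *In Set-up 2.1.1:*

1. *Let $M$ be the normalization of an irreducible component of $M_D^H$. If its sink has connected fibers over $S$, then $M$ satisfies (a) and (b).*
2. *The normalization $N$ of any irreducible component of $N_D$ is the sink of such an $M$, and it satisfies (c).*

*Proof.* By Lemma 2.2.1, $M/S$ is formally locally trivial. Each connected component of $M_s$ is the normalization of an irreducible component of $M^H_{D,s}$. The morphism $h$ is projective, and $A$ is finite over the Hitchin base. Functions of weight zero are determined by their restriction to the sink, so they come from $S$. Hence $A_s$ is connected, and so is $M_s$.

*The symplectic form.* Consider a family of Higgs bundles over a base which is smooth over $S$. For a vertical tangent vector $v$, let $\kappa(v)\in H^1(X_s,\operatorname{ad}E)$ be the Kodaira–Spencer class of the underlying bundles. Define
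$$\lambda(v)=\int_{X_s}\langle\theta\wedge\kappa(v)\rangle\, c_1(\mathcal O_X(1))^{n-1}.$$
This is a regular relative one-form of weight one. Let $M^\circ\subseteq M$ be the open set where the automorphism group is the generic one. Polystable families exist étale locally on $M^\circ$, so $\lambda$ is defined on its smooth locus. Put $\sigma=d\lambda$.

Let $C\subseteq X_s$ be a general complete intersection curve. The map $\pi_1(C)\to\pi_1(X_s)$ is onto. Restriction $M_{D,s}\to M_D(C)$ is therefore injective and finite, and it preserves automorphism groups. It also preserves $\lambda$, up to a constant. Let $Q$ be the image of $M_s$. Irreducible components are topologically determined, so $Q$ is closed for both the Dolbeault and the Betti structure.

The strata of $M_D(C)$ with fixed automorphism group are hyperkähler manifolds for the $L^2$-metric [H1, Fu]. Their complex structures $I$ and $J$ are the Dolbeault and the Betti one, and their holomorphic symplectic form is $d\lambda$. The intersection of $Q$ with a stratum is analytic for $I$ and for $J$.

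Such a set is locally a finite union of totally geodesic hyperkähler submanifolds [Ve]. Indeed, its smooth locus is hyperkähler, hence totally geodesic. By real analyticity, each local branch is then the exponential image of a limit of its tangent spaces.

In particular, all these intersections have even dimension. Thus $M_s^\circ$ is a hyperkähler manifold whose complement has codimension at least two. So $\sigma$ extends to a symplectic form on the smooth locus of $M/S$.

Let $D$ be a prime divisor on a resolution of $M_s$. The space $M_{D,s}$ is a good quotient of Simpson's representation space. After a finite extension, the valuation ring of $D$ therefore lifts to that space, with polystable generic point. The pull-back of $\lambda$ is then regular, so $\lambda$ has no pole along $D$. This proves (a).

*Commutativity.* Let $f,f'$ be Hitchin Hamiltonians of $C$ of weights $w,w'$. Each is obtained by applying a linear functional to an invariant polynomial in $\theta$. Using harmonic representatives of tangent vectors, we get $|df|\le c\,\|\theta\|_\infty^{w-1}$, where $c$ denotes a constant. Hence, on the hyperkähler manifold $M_s^\circ$,
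$$|\{f,f'\}|\le c\,\|\theta\|_\infty^{w+w'-2}.$$
By Simpson's estimate, in the form of [Mo, Proposition 2.1], $\|\theta\|_\infty\le c(1+\rho)$, where $\rho$ bounds the eigenvalues of $\theta$. So $\{f,f'\}(t\cdot m)=O(t^{w+w'-2})$ as $t\to+\infty$.

On the other hand, $\{f,f'\}$ has weight $w+w'-1$. It must therefore vanish. The algebra $\mathcal O(M_s)$ is integral over the algebra of these Hamiltonians, and (b) follows.

*The sink.* Let $N'\subseteq N_D$ be an irreducible component, and let $H$ be the automorphism group of its general point. Choose a component of $M_D^H$ containing $N'$, and let $M$ be its normalization.

The Higgs bundles with semistable underlying bundle form a non empty open subset of $M$, which flows to the pre-image of $N_D$. This pre-image is therefore the sink. It is irreducible and finite over $N_D$, so its image is $N'$.

Let $x\in N'_s$ be general. The branches of $Q$ at $x$ lie in the stratum of $x$. On the tangent space of a branch the weights are $0$ and $1$, and $J$ exchanges the two weight spaces. The fixed locus of the branch thus has half its dimension, and it is the germ of $N'_s$. So the tangent space of the branch is $T_xN'_s\oplus JT_xN'_s$. Since branches are totally geodesic, there is only one. The sink is thus finite and birational over $N'$, and it satisfies (c). ∎

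### 2.5. A smooth model

We return to Set-up 2.3.1, with $S$ affine and $K_S$ trivial. Let $Y\to M\setminus\Sigma$ be the minimal resolution of the transversal ADE singularities, obtained by repeatedly blowing up the singular locus. Then $Y/S$ is smooth with irreducible fibers, $\mathbb G_m$ acts on $Y$, and $\sigma$ is symplectic on $Y$.

**Lemma 2.5.1. (The smooth model)**

1. *There is an invariant open subset of $Y$ which is symplectically isomorphic to the relative cotangent bundle $T^*F$. Here $F/S$ is smooth with irreducible fibers, and $F\to N\setminus\Sigma$ is proper and birational.*
2. *The rational map $\pi:Y\dashrightarrow N$, given by taking limits, is generically finite on $P$.*
3. *For $i\le2$ we have $H^i(Y,\mathcal O)=H^i(M,\mathcal O)$, and this group has no negative weights.*
4. *The $\mathcal O(A)$-module $H^1(Y,\mathcal O)$ is torsion-free.*

*Proof.* (1) Take the pre-image in $Y$ of the set of points of $M^0$ whose limit is not in $\Sigma$. Let $F$ be its sink. By Lemma 2.3.2.(3), $F$ is proper and birational over $N\setminus\Sigma$.

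Along $F$ the tangent weights are non negative, and $\sigma$ pairs the weight $w$ with $1-w$. So the weights are $0$ and $1$, and the open Białynicki-Birula cell is a vector bundle over $F$. The form $\lambda$ has weight one and $\iota_e\lambda=0$. It therefore defines a linear map from this bundle to $T^*F$. This map is an isomorphism because $d\lambda$ is non degenerate.

(2) By Lemma 2.3.2.(1), a general cotangent fiber of $F_s$ meets the fiber of $h$ over the vertex only at the origin. By homogeneity, $h$ is finite on that cotangent fiber. So $(\pi,h)$ is generically finite.

(3) The equality holds because $M$ is Cohen–Macaulay with rational singularities and $\Sigma$ has codimension at least four. For the weights we argue as in [Te]. Compute the cohomology on an equivariant resolution of $M$, using its Białynicki-Birula stratification.

The local cohomology sheaf of $\mathcal O$ along a cell with normal bundle $\mathcal N$ has a filtration with quotients $\operatorname{Sym}^k\mathcal N\otimes\det\mathcal N$. The cell is affine over its fixed component. Functions on the cell have non negative weights, and normal vectors have positive weights. So no negative weights occur.

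(4) We have $\mathcal O_M\simeq\omega_M$ and $M$ has rational singularities. Apply Kollár's theorem [Ko] that the higher direct images of the dualizing sheaf under a surjective projective morphism are torsion-free. ∎

## 3. The Hitchin connection

### 3.1. The statement

Let $L$ be a line bundle on a smooth $S$-variety. A *heat operator* over a vector field $\xi$ on $S$ is an operator on $L$ which is locally the sum of a first order operator lifting $\xi$ and a relative differential operator of order at most two [GJ].

**Theorem 3.1.1. (The Hitchin connection in arbitrary dimension)** *In Set-up 2.1.1, let $q:N\to S$ be the normalization of an irreducible component of $N_D$, and assume that its fibers are connected. Let $L$ be a line bundle on $N$ which is nef and big on every fiber. Then:*

1. *The morphism $q$ is flat. Each $N_s$ is the normalization of a component of $N_{D,s}$, and there is an effective $\mathbb Q$-divisor $B_s$ such that $(N_s,B_s)$ is klt and $K_{N_s}+B_s\sim_{\mathbb Q}0$.*
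2. *We have $H^i(N_s,L)=0$ for $i>0$. The sheaf $q_*L$ is a vector bundle with fibers $H^0(N_s,L)$.*
3. *The bundle $q_*L$ has a canonical projectively flat connection, induced by heat operators.*

*The same conclusions, apart from the modular description of $N_s$, hold for the sink of every conical integrable system.*

The fibers of $q$ are normal by Lemma 2.2.1, so they become connected after replacing $S$ by the Stein factorization of $q$, which is finite étale over $S$. "Canonical" means that the construction involves no choices beyond the data of the set-up. It commutes with étale base change.

**Remark 3.1.2. (Relation to earlier work)** For curves, the connection is due to Hitchin [H2] and to Axelrod–Della Pietra–Witten [ADW], following Welters' treatment [We] of abelian varieties. Algebraic constructions and extensions are in [Fa, GJ, BBMP], and the parabolic case is in [BMW]. The paper [BBMP] notes the lack of a direct construction for arbitrary reductive groups, even on curves.

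The closest results are the metaplectic ones of Scheinost–Schottenloher [SS] and Andersen–Gammelgaard–Lauridsen [AGL]. The latter apply to rigid families of Kähler structures on a prequantized manifold with a metaplectic structure and with $H^{0,1}=0$. Theorem 3.1.1 needs no smoothness, no square root of the canonical bundle, no vanishing of $H^{0,1}$, and no relation between $L$, $K_N$ and the symplectic form.

The idea of viewing Hitchin's connection as a quantization of isomonodromy appears in [BF]. Sections 3.3 and 3.4 adapt standard arguments on quantizations [Fe, BK, Lo]. The identification of $R^ih_*\mathcal O$ with differential forms on the base is due to Matsushita [Ma] for compact Lagrangian fibrations, and to Frenkel–Teleman [FT] for the stack of Higgs bundles on a curve. We use it only over the smooth fibers.

### 3.2. The boundary of the compactification

**Proposition 3.2.1. (Calabi–Yau type)** *In Set-up 2.3.1 with $S$ a point, there is an effective $\mathbb Q$-divisor $B$ such that $(N,B)$ is klt and $K_N+B\sim_{\mathbb Q}0$.*

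*Proof.* We may assume $d>0$. Let $o\in A$ be the vertex, and consider the geometric quotients
$$Z=(M\setminus h^{-1}(o))/\mathbb G_m,\qquad Z'=(M^0\setminus N)/\mathbb G_m=\operatorname{Proj}_N\mathcal O_{M^0}.$$
The first is the boundary of the compactification of $M$, and it is projective by [dC, Proposition 3.2.2]. The second is projective over $N$, with connected fibers. Both are normal, with function field $\mathbb C(M)^{\mathbb G_m}$.

Choose $m>d$ so divisible that $\mathcal O(A)_m$ has no base point outside $o$. Let $f\in\mathcal O(A)_m$ be general. The form
$$\Phi=(\iota_e\sigma^d)^{\otimes m}/f^d$$
has weight zero and is basic. It is thus a rational $m$-canonical form on $\mathbb C(M)^{\mathbb G_m}$. On $Z$ and on $Z'$ put $\Delta=-\frac1m\operatorname{div}\Phi$, so that $K+\Delta\sim_{\mathbb Q}0$.

Away from its fixed points, $M$ is locally of the form $\mathbb G_m\times^\Gamma T$ with $\Gamma$ finite, and the quotient is $T/\Gamma$ [dC, Lemma 3.5.1]. The variety $T$ has canonical singularities, and $\iota_e\sigma^d$ generates $\omega_T$. Therefore $K+\Delta$ pulls back to $K_T+\frac dm\operatorname{div}(f|_T)$.

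It follows that $\Delta$ is effective on both quotients. By Bertini's theorem, $(Z,\Delta)$ is klt. The two pairs are proper and are defined by the same form $\Phi$, so they have the same discrepancies. Hence $(Z',\Delta)$ is klt too.

We conclude by Ambro's theorem [Am, Theorem 0.2]: if a projective klt pair with $K+\Delta\sim_{\mathbb Q}0$ has a contraction onto a normal variety, then that variety also carries such a boundary. ∎

### 3.3. Local star products

Until the end of §3.7 we work in Set-up 2.3.1, with $S=\operatorname{Spec}R$ and $K_S$ trivial. We give $Y$ the topology of invariant open subsets, which has a basis of affine ones. The Poisson bracket has weight $-1$. We fix its sign so that on $T^*F$ it is induced by the commutator of differential operators.

Let $U\subseteq Y$ be open and invariant. Let $\widehat{\mathcal O}_{\le m}(U)$ be the space of formal sums $\sum_{w\le m}f_w$ with $f_w\in\mathcal O(U)_w$, and let $\widehat{\mathcal O}(U)$ be the union over $m$.

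A *star product* is an associative unital product on $\widehat{\mathcal O}(U)$ of the form
$$f*g=fg+\tfrac12\{f,g\}+B_2(f,g)+B_3(f,g)+\cdots,$$
where $B_k$ is bidifferential of weight $-k$ and $B_2$ is symmetric. An operator is *small* if it has the form $\sum_{k\ge2}T_k$, with $T_k$ a differential operator of weight $-k$.

**Lemma 3.3.1.** *Let $U\subseteq Y$ be invariant and affine.*

1. *There is a star product on $U$. Any two are intertwined by an operator $1+\text{small}$.*
2. *Every small derivation is $\operatorname{ad}(a)$, and every automorphism $1+\text{small}$ is $\operatorname{Ad}(1+a)$, for a unique $a\in\widehat{\mathcal O}_{\le-1}(U)$.*
3. *For every vector field $\xi$ on $S$ there is a derivation $\xi_U+\text{small}$, where $\xi_U$ is an invariant vector field which lifts $\xi$ and preserves the bracket. Two such derivations differ by $\operatorname{ad}(a)$, with $a\in\widehat{\mathcal O}_{\le1}(U)$.*

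*Proof.* (1) There is an invariant torsion-free symplectic connection on $U$. Its Fedosov product [Fe] is homogeneous and satisfies $B_k(f,g)=(-1)^kB_k(g,f)$.

Suppose that two products agree in orders less than $k$, where $k\ge2$. Their difference in order $k$ is a Hochschild cocycle. It is thus the sum of a symmetric coboundary and a bivector of weight $-k$. By associativity in order $k+1$, this bivector corresponds to a closed two-form of weight $2-k$.

For $k=2$ the form is zero, by the symmetry of $B_2$. For $k\ge3$ it is exact by (1), and we remove it by exponentiating a vector field of weight $1-k$. We remove the coboundary by an operator $1+T_k$. Iterating, we obtain the intertwiner.

(2) The leading term of a small derivation is a symplectic vector field of weight $-k$, with $k\ge2$. By formula (1), it has a unique Hamiltonian of weight $1-k$. Subtract the corresponding inner derivation and iterate. For automorphisms, take logarithms.

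(3) Take an invariant lift of $\xi$. The Lie derivative of $\sigma$ along it is closed of weight one, hence exact. So we can correct the lift to one, $\xi_U$, which preserves $\sigma$.

Over $R[\epsilon]/\epsilon^2$, transport the product by $1+\epsilon\xi_U$. The proof of (1) applies over this ring, and it gives an intertwiner with the original product. We may take the intertwiner to be the identity modulo $\epsilon$. This yields the derivation.

Two choices of $\xi_U$ differ by the Hamiltonian field of a function $f$ of weight one. Since $B_2$ is symmetric, $\operatorname{ad}(f)=\{f,\cdot\}+\text{small}$. We conclude by (2). ∎

The same use of leading terms shows that the center of $\widehat{\mathcal O}$ is the sheaf $\mathcal Z=p^{-1}\mathcal O_S$. We have
$$H^i(Y,\mathcal Z)=0\quad\text{for }i>0.\tag{2}$$
Indeed, $Y/S$ is smooth and surjective with irreducible fibers. So the Cousin resolution of $\mathcal O_S$ pulls back to a flasque resolution of $\mathcal Z$ with the same global sections. The same argument applies to $F/S$.

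### 3.4. Construction of the quantization

Let $\Lambda$ be a $\mathbb G_m$-linearized line bundle on $Y$. For a homogeneous unit $g$, put $v_g=\frac1{2g}\{\cdot,g\}$.

A *$\Lambda$-quantization* is a sheaf $\mathcal W$ of filtered algebras with an atlas of the following kind. A chart consists of an invariant affine open set $U$, a homogeneous generator $\varepsilon$ of $\Lambda|_U$, and an identification of $\mathcal W|_U$ with a star product algebra. The change from a chart with generator $\varepsilon$ to one with generator $g\varepsilon$ must have the form
$$1+v_g+\text{small}.\tag{3}$$
Isomorphisms of $\Lambda$-quantizations must have the form $1+\text{small}$ in charts with the same generator. The graded pieces of $\mathcal W$ are the sheaves $\mathcal O_w$.

**Lemma 3.4.1.** *There is a $\Lambda$-quantization of $Y$, and it is unique up to a unique isomorphism. The same holds on $T^*F$.*

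*Proof.* The automorphism $f\mapsto g^{-1}*f*g$ is pro-unipotent, and its square root has the form (3). Choose charts on a finite affine cover. By Lemma 3.3.1.(1), there are isomorphisms $\phi_{ij}$ of the form (3) on the overlaps.

The $v_{g_{ij}}$ form a cocycle. So Lemma 3.3.1.(2) gives $\phi_{ij}\phi_{jk}\phi_{ki}=\operatorname{Ad}(1+a_{ijk})$ for unique $a_{ijk}\in\widehat{\mathcal O}_{\le-1}$. The leading terms of the $a_{ijk}$ form a cocycle, whose class lies in $H^2(Y,\mathcal O)_w$ for some $w<0$.

This group is zero by Lemma 2.5.1.(3). We can therefore modify the $\phi_{ij}$ by inner automorphisms so as to lower $w$. The process converges, and this proves existence.

In the same way, the vanishing of $H^1$ in negative weights gives an isomorphism between any two quantizations. The vanishing of $H^0$ in negative weights gives its uniqueness. On $T^*F$, all these groups vanish because $T^*F$ is affine over $F$ with non negative weights. ∎

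### 3.5. A Poincaré lemma

The filtration of $\mathcal W$ gives connecting maps
$$\partial:H^i(Y,\mathcal O)_w\longrightarrow H^{i+1}(Y,\mathcal O)_{w-1},$$
and similarly on invariant open subsets. They satisfy $\partial^2=0$. Up to sign, they are given by the cup product with the cocycle $(v_{g_{ij}})$. In particular, $\partial(f\kappa)=\partial f\cup\kappa+f\,\partial\kappa$ for a function $f$.

**Lemma 3.5.1. (Poincaré lemma)** *Assume that $\Lambda$ is ample on the general fiber $P$ of $h$.*

1. *If $f\in H^0(Y,\mathcal O)$ and $\partial f=0$, then $f\in R$.*
2. *If $\kappa\in H^1(Y,\mathcal O)_w$ with $w\ge0$ and $\partial\kappa=0$, then $\kappa=\partial H$ for some $H\in\mathcal O(A)_{w+1}$.*

*Proof.* Choose a dense invariant affine open set $A^\circ\subseteq A$ over which $h$ is smooth and its fibers are Lagrangian abelian varieties polarized by $\Lambda$. Put $c=\frac12c_1(\Lambda)$.

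Let $f$ be a function on $A^\circ$. On each fiber $P$, the class $\partial f$ is the contraction of $c$ with the Hamiltonian vector field of $f$. Contraction with a polarization is an isomorphism $H^0(P,T_P)\to H^1(P,\mathcal O_P)$. So $df\mapsto\partial f$ defines isomorphisms
$$\Omega^i_{A^\circ/S}\simeq R^ih_*\mathcal O|_{A^\circ}.$$
Since $\partial(f\,\partial g)=\partial f\cup\partial g$, they identify $\partial$ with the de Rham differential in degrees zero and one.

(1) We get $df=0$, hence $e(f)=0$, so $f$ has weight zero.

(2) Over $A^\circ$, the class $\kappa$ corresponds to a closed one-form $\eta$ of weight $w+1$. So $\kappa=\partial H$ there, with $H=\eta(e)/(w+1)$. We claim that $H$ is regular on $A$.

Let $v$ be the vertical vector field which is dual to $h^*\eta$ under $\sigma$. On a fiber $P$ we have $\kappa=\pm\iota_vc$ and $\lambda(v)=\pm\eta(e)$. Represent $c|_P$ by a translation invariant form, and contract the identity $\lambda\wedge c^d=0$ with $v$. We find
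$$H=\text{const}\cdot\int_P\lambda\wedge\kappa\wedge c^{d-1}.\tag{4}$$

Let $A'$ be the smooth locus of $A$, with $h(\Sigma)$ removed. Its complement has codimension at least two, and $Y$ is proper and surjective over it. Let $\nu$ generate $K_S$. The pull-back of $\nu$ to $A'$ is nowhere zero, because its further pull-back to $Y$ is nowhere zero.

The product $\nu\wedge\lambda$ is an absolute holomorphic form on $Y$. Represent $\kappa$ and $c$ by smooth $\bar\partial$-closed forms on $Y$, and push forward $\nu\wedge\lambda\wedge\kappa\wedge c^{d-1}$ to $A'$. We obtain a $\bar\partial$-closed current of type $(\dim S,0)$, that is, a holomorphic form.

By (4), this form is a non zero constant multiple of $H\nu$ on $A^\circ$. So $H$ is regular on $A'$, and by normality it is regular on $A$.

Finally, $\kappa-\partial H$ vanishes over $A^\circ$. It is zero by Lemma 2.5.1.(4). ∎

### 3.6. Rigidity of the quantization

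Call a derivation of $\mathcal W$ *admissible over $\xi$* if, in charts, it is locally the sum of an inner derivation and a derivation as in Lemma 3.3.1.(3).

This notion does not depend on the chart. Indeed, conjugation by (3) changes $\xi_U+\text{small}$ by $\pm\frac12\operatorname{ad}(\xi_U(g)/g)$ and by a small operator. Admissible derivations are closed under commutators and under multiplication by $R$.

**Proposition 3.6.1. (Rigidity)** *Assume that $\Lambda$ is ample on $P$. Then $\Gamma(Y,\mathcal W)=R$. For every vector field $\xi$ on $S$ there is a unique admissible derivation $\delta_\xi$ of $\mathcal W$ over $\xi$. Locally,*
$$\delta_\xi=\xi_U+\text{small}+\operatorname{ad}(b),\qquad b\in\mathcal W_{\le2}.$$
*The map $\xi\mapsto\delta_\xi$ is $R$-linear and preserves brackets.*

*Proof.* The leading term $f$ of a global section satisfies $\partial f=0$. So it lies in $R$, by Lemma 3.5.1.(1). After subtracting it, we are left with a section of negative degree, which must be zero. This proves the first assertion.

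An admissible derivation over $0$ is locally inner, so it is a global section of $\mathcal W/\mathcal Z$. By (2) it comes from $\Gamma(Y,\mathcal W)=R$, and so it is zero. This proves uniqueness, which implies the last assertion.

For existence, choose local derivations $\delta_i$ as in Lemma 3.3.1.(3). Their differences lie in $\operatorname{ad}(\mathcal W_{\le1})$, and they define a class in $H^1(Y,\mathcal W_{\le1}/\mathcal Z)$. By (2), this class lifts to $H^1(Y,\mathcal W_{\le1})$. It is enough to show that
$$H^1(Y,\mathcal W_{\le1})\longrightarrow H^1(Y,\mathcal W_{\le2})$$
is zero, for then suitable derivations $\delta_i+\operatorname{ad}(b_i)$ with $b_i\in\mathcal W_{\le2}$ glue.

We compute on a finite invariant affine cover. Consider a cocycle with values in $\mathcal W_{\le w}$, where $w\le1$. Its leading class $\kappa\in H^1(Y,\mathcal O)_w$ satisfies $\partial\kappa=0$.

If $w<0$, then $\kappa=0$ by Lemma 2.5.1.(3). If $w\ge0$, then $\kappa=\partial H$ by Lemma 3.5.1.(2), and we lift $H$ locally to $\mathcal W_{\le w+1}$. In both cases, we can subtract the coboundary of a cochain in $\mathcal W_{\le w+1}$ and obtain a cocycle in $\mathcal W_{\le w-1}$. The process converges, because the filtration is complete. ∎

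### 3.7. Proof of Theorem 3.1.1

By Proposition 2.4.1, it is enough to treat Set-up 2.3.1. The description of the fibers $N_s$ follows from Lemma 2.2.1.

Part (1) is Proposition 3.2.1. The Kawamata–Viehweg vanishing theorem for $(N_s,B_s)$ gives $H^i(N_s,L)=0$ for $i>0$. Part (2) then follows from flatness and base change.

We prove (3). We may assume that $S$ is affine with $K_S$ trivial, since the construction will commute with restriction.

*The twisting line bundle.* The rational map $\pi:Y\dashrightarrow N$ is defined outside a subset of codimension two. So $\pi^*L$ extends uniquely to a linearized line bundle $L_Y$ on $Y$. Let $\mathcal F\subset T_{Y/S}$ be the saturated subsheaf tangent to the fibers of $T^*F\to F$. Put
$$\Lambda=L_Y^{\otimes2}\otimes(\det\mathcal F)^{-1}.$$

By Lemma 2.5.1.(2), $L_Y|_P$ is big. Since $P$ is an abelian variety, it is ample. The line bundle $\det\mathcal F|_P$ maps non trivially to $\bigwedge^dT_{Y/S}|_P$, which is an iterated extension of trivial bundles. So $(\det\mathcal F)^{-1}|_P$ is effective, hence nef. Therefore $\Lambda|_P$ is ample, and Proposition 3.6.1 applies to the $\Lambda$-quantization $\mathcal W$.

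*Differential operators.* On $T^*F$, the bundle $\Lambda$ is the pull-back of $L^2\otimes K_{F/S}^{-1}$. Let $V\subseteq F$ be affine, with relative étale coordinates $x$ and a generator $\ell$ of $L$. The Weyl symbol identifies the algebra $\mathcal D_L(V)$ of relative differential operators on $L$ with $\mathcal O(T^*V)$, equipped with the Moyal product. We attach to this chart the generator $\varepsilon=\ell^2/dx$.

The subprincipal symbol of an operator on half-densities does not depend on the coordinates. Conjugation by a unit $u$ adds $\{\cdot,u\}/u$ to the symbol, up to a small operator. Since $\ell=\varepsilon^{1/2}(dx)^{1/2}$ formally, the changes of charts have the form (3).

These charts thus define a $\Lambda$-quantization of $T^*F$. By Lemma 3.4.1 it is canonically isomorphic to $\mathcal W|_{T^*F}$. In particular, $\mathcal W(T^*V)=\mathcal D_L(V)$ as filtered algebras.

*Heat operators.* Let $\tilde\xi$ be the first order operator on $L|_V$ which lifts $\xi$ and kills $x$ and $\ell$. The Moyal product has constant coefficients. So the commutator with $\tilde\xi$ is a derivation as in Lemma 3.3.1.(3).

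An invariant open set which contains a point of the zero section contains the whole cotangent fiber through it. By Proposition 3.6.1, $\delta_\xi$ is therefore, locally on $F$, the commutator with a heat operator $\tilde\xi+b$.

This heat operator is unique up to $\mathcal Z$. By (2) for $F$, the local operators glue to a heat operator $D_\xi$ on $F$, which is unique up to $R$. Modulo $R$, it depends $R$-linearly on $\xi$.

The operator $[D_\xi,D_{\xi'}]-D_{[\xi,\xi']}$ is a relative differential operator. Its commutator action on $\mathcal D_L$ is $[\delta_\xi,\delta_{\xi'}]-\delta_{[\xi,\xi']}=0$. Hence it lies in $R$.

Finally, $N$ is normal and $\Sigma\cap N$ has codimension at least two. By Lemma 2.5.1.(1), we get $H^0(F,L)=H^0(N,L)$. The operators $D_\xi$ act on this module and define a projectively flat connection on $q_*L$.

No choices were made, and every step commutes with étale base change. ∎

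### 3.8. Comparison with Hitchin's connection, and consequences

**Proposition 3.8.1. (Uniqueness)** *Suppose that $Y\setminus T^*F$ has codimension at least two. Then every heat operator over $\xi$ on $L|_F$ equals $D_\xi$, up to a function on $S$. In particular, for $G=SL_r$ and curves of genus at least three, our connection is Hitchin's.*

*Proof.* The difference of two heat operators over $\xi$ is a section of $\mathcal W$ on $T^*F$. By Hartogs' theorem, applied in charts, it extends to $Y$. So it lies in $R$, by Proposition 3.6.1.

In the case of curves, $Y$ is the locus of stable Higgs bundles and $F$ is the locus of stable bundles. The codimension condition holds, and Hitchin's connection is given by heat operators on $F$ [H2, BBMP]. ∎

**Corollary 3.8.2. (Quantum representations)** *In the situation of Theorem 3.1.1, the Verlinde number $r=h^0(N_s,L)$ does not depend on $s$. If $r>0$, there is a canonical homomorphism*
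$$\pi_1(S,s)\longrightarrow PGL\big(H^0(N_s,L)\big),$$
*and $\operatorname{ch}(q_*L)=r\exp(c_1(q_*L)/r)$ in $H^*(S,\mathbb Q)$.*

*Proof.* These are properties of every projectively flat vector bundle. ∎

**Corollary 3.8.3. (Variations of Hodge structure)** *Let $M$ be the normalization of any irreducible component of $M_D$. Its sink $N$ parameterizes polarizable complex variations of Hodge structure. Suppose that $N/S$ has connected fibers and that $N$ meets the smooth locus of $M$. Then the conclusions of Theorem 3.1.1 for conical integrable systems hold for $N$.*

*Proof.* Properties (a) and (b) hold by Proposition 2.4.1.(1). At a smooth point of $M$ on the sink, the tangent weights are non negative, and $\sigma$ pairs $w$ with $1-w$. This gives (c). ∎

**Remark 3.8.4.** We do not prove that these representations are unitary. When $Y\setminus T^*F$ contains divisors, $\det\mathcal F$ can be replaced by any other linearized extension of the pull-back of $K_{F/S}$ for which $\Lambda|_P$ stays ample, and the connection may change. For this reason we make no comparison with [GJ] in genus two and rank two.

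## References

[ADW] S. Axelrod, S. Della Pietra, E. Witten, *Geometric quantization of Chern–Simons gauge theory*, J. Differential Geom. 33 (1991).

[AGL] J. E. Andersen, N. L. Gammelgaard, M. R. Lauridsen, *Hitchin's connection in metaplectic quantization*, Quantum Topol. 3 (2012).

[Am] F. Ambro, *The moduli b-divisor of an lc-trivial fibration*, Compos. Math. 141 (2005).

[BBMP] T. Baier, M. Bolognesi, J. Martens, C. Pauly, *The Hitchin connection in arbitrary characteristic*, arXiv:2002.12288.

[Be] A. Beauville, *Symplectic singularities*, Invent. Math. 139 (2000).

[BF] D. Ben-Zvi, E. Frenkel, *Geometric realization of the Segal–Sugawara construction*, LMS Lecture Note Ser. 308 (2004).

[BK] R. Bezrukavnikov, D. Kaledin, *Fedosov quantization in algebraic context*, Mosc. Math. J. 4 (2004).

[BMW] I. Biswas, S. Mukhopadhyay, R. Wentworth, *A Hitchin connection on non abelian theta functions for parabolic $G$-bundles*, arXiv:2103.03792.

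[dC] M. A. A. de Cataldo, *Projective compactification of Dolbeault moduli spaces*, arXiv preprint (2018).

[Fa] G. Faltings, *Stable $G$-bundles and projective connections*, J. Algebraic Geom. 2 (1993).

[Fe] B. Fedosov, *A simple geometrical construction of deformation quantization*, J. Differential Geom. 40 (1994).

[FT] E. Frenkel, C. Teleman, *Geometric Langlands correspondence near opers*, J. Ramanujan Math. Soc. 28A (2013).

[Fu] A. Fujiki, *Hyperkähler structure on the moduli space of flat bundles*, Lecture Notes in Math. 1468 (1991).

[GJ] B. van Geemen, A. J. de Jong, *On Hitchin's connection*, J. Amer. Math. Soc. 11 (1998).

[GM] W. Goldman, J. Millson, *The deformation theory of representations of fundamental groups of compact Kähler manifolds*, Publ. Math. IHÉS 67 (1988).

[H1] N. Hitchin, *The self-duality equations on a Riemann surface*, Proc. London Math. Soc. 55 (1987).

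[H2] N. Hitchin, *Flat connections and geometric quantization*, Comm. Math. Phys. 131 (1990).

[Ka] D. Kaledin, *Symplectic singularities from the Poisson point of view*, J. Reine Angew. Math. 600 (2006).

[Ko] J. Kollár, *Higher direct images of dualizing sheaves I*, Ann. of Math. 123 (1986).

[Lo] I. Losev, *Isomorphisms of quantizations via quantization of resolutions*, Adv. Math. 231 (2012).

[Ma] D. Matsushita, *Higher direct images of dualizing sheaves of Lagrangian fibrations*, Amer. J. Math. 127 (2005).

[Mo] T. Mochizuki, *Asymptotic behaviour of certain families of harmonic bundles on Riemann surfaces*, J. Topol. 9 (2016).

[On] T. Ono, *Structure of the Kuranishi spaces of pairs of Kähler manifolds and polystable Higgs bundles*, arXiv:2310.06439.

[S1] C. Simpson, *Higgs bundles and local systems*, Publ. Math. IHÉS 75 (1992).

[S2] C. Simpson, *Moduli of representations of the fundamental group of a smooth projective variety II*, Publ. Math. IHÉS 80 (1994).

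[SS] P. Scheinost, M. Schottenloher, *Metaplectic quantization of the moduli spaces of flat and parabolic bundles*, J. Reine Angew. Math. 466 (1995).

[Te] C. Teleman, *The quantization conjecture revisited*, Ann. of Math. 152 (2000).

[Ve] M. Verbitsky, *Hypercomplex varieties*, Comm. Anal. Geom. 7 (1999).

[We] G. Welters, *Polarized abelian varieties and the heat equations*, Compos. Math. 49 (1983).
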